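\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dG}{d\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Zs}{\mathbb{Z}^2_*}
\newcommand{\ev}[1]{\langle #1\rangle_\psi}

\title[Excitation Spectrum of a Magnetized Fermi Gas]{The Fermi gas in a constant magnetic field: Excitation spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the low-lying spectrum of a two-dimensional gas of interacting fermions in a constant magnetic field, in the mean-field limit with an integer number of filled Landau levels. On the scale of the cyclotron energy, the eigenvalues converge with their multiplicities to those of a free Bose field. Its frequencies are the Bernstein modes predicted by the random phase approximation. The interaction need not be small, and it may be the logarithmic Coulomb potential. We also obtain the spectral gap, the correlation energy and the dynamic structure factor. The proof rests on asymptotics of the Laguerre form factors and on a many-body collapsing estimate for the particle--hole part of the density.
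\end{abstract}
\maketitle

\section{Introduction}

Consider $N$ spinless fermions on the torus $\mathbb{T}^2=\mathbb{R}^2/(2\pi\mathbb{Z})^2$, with the Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N h_j+\frac1N\sum_{i<j}V(x_i-x_j),\qquad h=\frac12(-i\hbar\nabla-A)^2,\qquad \operatorname{curl}A=b.
\end{equation}
It acts on $\bigwedge^N\mathfrak h$, where $\mathfrak h$ is the $L^2$ space with magnetic periodic boundary conditions. We choose positive integers $d$ and $\nu$ and set
\begin{equation}\label{parameters}
N=\nu d,\qquad \hbar=\sqrt{\pi/N},\qquad b=\frac{\hbar d}{2\pi}.
\end{equation}
The torus then carries $d$ flux quanta, and the eigenvalues of $h$ are the Landau levels $\hbar b(n+\frac12)$, $n\geq0$, each of multiplicity $d$. The particles exactly fill the lowest $\nu$ levels. We write $\Phi$ for the corresponding Slater determinant, the Fermi sea. The Fermi energy is $\hbar b\nu=\frac12$, and the cyclotron radius at this energy is $1/b$. All limits are taken along a sequence such that
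\begin{equation}\label{limit}
N\to\infty,\qquad b^{-2}=\frac{4\pi\nu}{d}\to R^2\in(0,\infty).
\end{equation}
This is the usual mean-field scaling for fermions, with a magnetic field of order one. With $\Zs=\mathbb{Z}^2\setminus\{0\}$, the interaction is assumed to satisfy
\begin{equation}\label{potential}
V(x)=\sum_{k\in\Zs}v_ke^{ik\cdot x},\qquad 0\le v_k=v_{-k}\le C|k|^{-2}.
\end{equation}
The main example is the two-dimensional Coulomb gas in a neutralizing background, $v_k=g|k|^{-2}$, with any $g>0$.

The random phase approximation (RPA) of Bohm and Pines \cite{BP53} describes the excitations of a dense Fermi gas as independent bosons, whose frequencies are the zeros of a dielectric function. In a magnetic field these are the Bernstein modes \cite{Ber58}. They were computed for the two-dimensional electron gas in \cite{CQ74,HY76}, and Westfahl, Castro Neto and Caldeira \cite{WCC97} derived them by a formal bosonization of the Landau levels. The problem of this paper is to prove that they give the excited eigenvalues of \eqref{HN}.

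For mean-field bosons, the analogous problem was solved by Seiringer \cite{Sei11}, and in greater generality in \cite{GS13,LNSS15}. For fermions in one dimension there is the exact solution of the Luttinger model \cite{ML65}. For fermions in higher dimensions, rigorous work on the RPA has dealt mainly with the ground state energy without a magnetic field \cite{HPR20,BNPSS20,BNPSS21,BPSS23,CHN23,CHN24}. The collective modes of the effective bosonic Hamiltonian are studied in \cite{Ben21,CHN22}, and \cite{CHN23} compares them with the many-body Hamiltonian on a restricted class of states. These works do not identify individual excited eigenvalues of $H_N$. Indeed, without a field the free level spacing is of order $\hbar^2$, far below the collective energy scale $\hbar$.

With a magnetic field, the leading order of the ground state energy is known in several regimes \cite{LSY95,Per24}, and Bernstein modes have been analyzed for the linearized Vlasov equation \cite{BW20}. Stability theorems for the gap of free fermions \cite{Has19,DRS19} concern lattice models and interactions that are small compared with the gap. In \eqref{HN} the interaction shifts the excitation energies by amounts comparable to the gap $\hbar b$. To our knowledge, the RPA excitation spectrum has not previously been derived, with multiplicities, for a Fermi gas in more than one dimension.

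We now define the limiting objects.

\begin{definition}\label{def}
For $k\in\Zs$ and $m\geq1$ let $J_{k,m}=J_m(|k|R)$, where $J_m$ is the Bessel function. The dielectric function and the correlation energy are
\begin{equation}\label{dielectric}
\varepsilon_k(\omega)=1+4v_k\sum_{m\geq1}\frac{m^2J_{k,m}^2}{m^2-\omega^2},\qquad
E_c=\frac1{2\pi}\sum_{k\in\Zs}\int_0^\infty\big(\log\varepsilon_k(it)-\varepsilon_k(it)+1\big)\,dt.
\end{equation}
Let $\mathsf m$ be multiplication by $m$ on $\ell^2(\{1,2,\dots\})$, and let $w_k=(mJ_{k,m})_{m\geq1}$. The frequencies $0<\omega_{k,1}\le\omega_{k,2}\le\cdots$ are the square roots of the eigenvalues of
\[
\mathsf A_k=\mathsf m^2+4v_k|w_k\rangle\langle w_k|.
\]
On the bosonic Fock space $\mathcal F$ with annihilation operators $c_{k,m}$, we set
\[
\mathbb H=\sum_{k\in\Zs}\sum_{m\geq1}\omega_{k,m}\,c_{k,m}^*c_{k,m}.
\]
\end{definition}

Recall that $\sum_{m\geq1}J_m(z)^2\le\frac12$ and $\sum_{m\geq1}m^2J_m(z)^2=z^2/4$. Together with the min-max principle, these give
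\begin{equation}\label{basic}
m\le\omega_{k,m}\le\min\big\{m+1,\,m\sqrt{1+2v_k}\big\},\qquad
0\le\varepsilon_k(it)-1\le v_k\min\{2,\,|k|^2R^2t^{-2}\}.
\end{equation}
In particular, the $k$-th term of $E_c$ is $O(|k|v_k^2)$, so the sum converges. If $v_k>0$ and no $J_{k,m}$ vanishes, then $\omega_{k,m}$ is the unique zero of $\varepsilon_k$ in $(m,m+1)$. The equation $\varepsilon_k(\omega)=0$ is the Bernstein dispersion relation at zero temperature.

For a self-adjoint operator $T$, let $\mathbf n(T,I)\in\{0,1,\dots,\infty\}$ be the rank of its spectral projection $\one_I(T)$. Let $E_N$ be the lowest eigenvalue of $H_N$.

\begin{theorem}[Excitation Spectrum]\label{main}
Assume \eqref{parameters}, \eqref{limit} and \eqref{potential}. For large $N$ the eigenvalue $E_N$ is simple, and
\[
E_N=\langle\Phi,H_N\Phi\rangle+\hbar b\,\big(E_c+o(1)\big).
\]
For every compact interval $I$ whose endpoints are not in the spectrum of $\mathbb H$,
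\begin{equation}\label{count}
\lim_{N\to\infty}\mathbf n\Big(\frac{H_N-E_N}{\hbar b},\,I\Big)=\mathbf n(\mathbb H,I).
\end{equation}
\end{theorem}

Thus every finite sum of frequencies $\omega_{k,m}$ is a limit of rescaled excitation energies, and all limit points lie in the closure of the set of these sums. Below the energy $2$, Theorem \ref{main} and \eqref{basic} give the following.

\begin{corollary}\label{cor}
The spectral gap of $H_N$ is $\hbar b(1+o(1))$. Let $I\subset(1,2)$ be a compact interval whose endpoints are not of the form $\omega_{k,1}$. For large $N$, the number of eigenvalues of $H_N$ in $E_N+\hbar b\,I$ is exactly $\#\{k\in\Zs:\omega_{k,1}\in I\}$.
\end{corollary}

\begin{remark}\label{ess}
By \eqref{basic}, $\omega_{k,m}\to m$ as $|k|\to\infty$. Hence $\sigma(\mathbb H)+j\subset\sigma_{\rm ess}(\mathbb H)$ for every integer $j\geq1$. Near these points both sides of \eqref{count} are infinite.
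\end{remark}

The next result shows which of these eigenvalues are excited by a density perturbation. Let $\rho_k=\sum_je^{ik\cdot x_j}$, and let $\Psi_N$ be the normalized ground state.

\begin{theorem}[Dynamic Structure Factor]\label{structure}
Under the same assumptions, let $v_k>0$ and let $f$ be bounded and continuous. Then
\[
\lim_{N\to\infty}\frac1d\Big\langle\rho_k\Psi_N,\,f\Big(\frac{H_N-E_N}{\hbar b}\Big)\rho_k\Psi_N\Big\rangle
=\sum_{\omega>0:\ \varepsilon_k(\omega)=0}\frac{f(\omega)}{2v_k\,\varepsilon_k'(\omega)}.
\]
\end{theorem}

For the Coulomb potential, both $\sum v_k$ and $\sum|k|v_k$ diverge, so the Fourier modes of the interaction cannot be estimated one at a time. We sum them with the following inequality. Here $K$ is the kinetic energy above the Fermi sea in units of $\hbar b$, and $B_k$ is the part of $\rho_k$ that annihilates a particle--hole pair. Precise definitions are in Section \ref{notation}.

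\begin{theorem}[Collapsing Estimate]\label{collapse}
For all $\Lambda\geq2$ and all $\psi$ in the form domain of $K$,
\[
\sum_{k\in\Zs,\ |k|\le\Lambda}\|B_k\psi\|^2\lesssim d\,(\log\Lambda)\,\langle\psi,K\psi\rangle.
\]
\end{theorem}

For a single $k$, bounds on pair operators by the kinetic energy go back to \cite{HPR20}. In Theorem \ref{collapse} about $\Lambda^2$ modes are summed at the cost of a logarithm, by placing the particle and the hole at the same point. A one-body estimate of this type for the Landau Hamiltonian was proved by Dong \cite{Don19}.

The remaining difficulty is to exclude eigenvalues that the RPA does not predict, since most fermionic excitations are not made of the collective bosons. We construct a limiting Hilbert space that retains all states of bounded energy, and we show that it is a tensor product of $\mathcal F$ with a second space. Because the Landau levels are equally spaced, the second factor has only integer energies. By Remark \ref{ess}, it adds nothing to the spectrum.

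Section \ref{notation} fixes the notation. Section \ref{oneparticle} treats the one-particle operator and its form factors. Section \ref{estimates} proves Theorem \ref{collapse} and controls the high modes of the interaction. Section \ref{spectrum} proves Theorems \ref{main} and \ref{structure}, and Section \ref{conclusion} lists the cases that remain open. The appendix covers ultraproducts and the limiting quadratic Hamiltonian.

\section{Notation}\label{notation}

We take $N$ large, so that $\nu$ and $d$ are comparable. Constants, including those implicit in $\lesssim$, depend only on $R$ and on the constant in \eqref{potential}, unless indicated otherwise. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of an operator, and $\ev T=\langle\psi,T\psi\rangle$. Vectors need not be normalized.

Let $\mathsf n=h/(\hbar b)-\frac12$ be the Landau index, and put
\[
P=\one(\mathsf n<\nu),\qquad Q=1-P,\qquad \mathsf e=\mathsf n-\nu+\tfrac12,\qquad u_k=e^{ik\cdot x}.
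\]
On the fermionic Fock space over $\mathfrak h$, let $a(f)$ be the annihilation operators and $\dG$ the second quantization. Fix an orthonormal eigenbasis $(f_p)$ of $\mathsf e$, with eigenvalues $e_p$. Set $\eta_p=a(f_p)$ if $e_p>0$ and $\eta_p=a^*(f_p)$ if $e_p<0$, and define
\[
K=\sum_p|e_p|\,\eta_p^*\eta_p=\dG(\mathsf e)-\Tr(P\mathsf e),\qquad \cN=\sum_p\eta_p^*\eta_p\le2K.
\]
On $\bigwedge^N\mathfrak h$ we have $K=\dG(\mathsf n)-\Tr(P\mathsf n)$. There the eigenvalues of $K$ are nonnegative integers, and $\ker K=\mathbb C\Phi$.

For a bounded operator $X$ on $\mathfrak h$, let
\[
B(X)=\dG(PXQ),\qquad D(X)=\dG(PXP+QXQ)-\Tr(PX).
\]
With $B_k=B(u_k)$, $D_k=D(u_k)$ and $t_k=\Tr(Pu_k)$, we have
\begin{equation}\label{rho}
\rho_k=t_k+\sigma_k,\qquad \sigma_k=B_k+B_{-k}^*+D_k,\qquad D_k^*=D_{-k}.
\end{equation}
We also set $s_k=\|Qu_kP\|_2^2=N-\|Pu_kP\|_2^2=s_{-k}$. Then $\|\rho_k\Phi\|^2=|t_k|^2+s_k$.

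The following facts are standard.

\begin{lemma}\label{fock}
For bounded $X$ and $Y$:
\begin{enumerate}
\item[(a)] $\|D(X)\psi\|\le\|X\|\,\|\cN\psi\|$ and $|\ev{D(X)}|\le\|X\|\ev\cN$;
\item[(b)] $\|B(X)\psi\|^2\le\min\big\{\||\mathsf e|^{-1/2}PXQ\|_2^2,\ \|PXQ|\mathsf e|^{-1/2}\|_2^2\big\}\ev K$;
\item[(c)] $[B(X),B(Y)]=0$, $\ [B(X),D(Y)]=B(XQY-YPX)$, and
\[
[B(X),B(Y)^*]=\Tr(PXQY^*)+D(Z)\quad\text{with }\|Z\|\le\|X\|\|Y\|;
\]
\item[(d)] $\|B(X)^*\psi\|^2\le\|B(X)\psi\|^2+\|PXQ\|_2^2\|\psi\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In terms of the $\eta_p$, the operator $D(X)$ is the second quantization of an operator of norm at most $\|X\|$. This gives (a). For (b), write $B(X)=-\sum_{e_p<0}a(QX^*f_p)\eta_p$, use $\|a(f)\|=\|f\|$, and apply the Cauchy--Schwarz inequality with weights $|e_p|$. The second bound is obtained in the same way by summing over $e_p>0$. Part (c) follows from $[\dG(X),\dG(Y)]=\dG([X,Y])$, with $Z=PXQY^*P-QY^*PXQ$. When $X=Y$ we have $D(Z)\le0$, which gives (d).
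\end{proof}

Since $\Tr(P|\mathsf e|^{-1})\lesssim d\log d$, part (b) implies
\begin{equation}\label{crude}
\|B(X)\psi\|\lesssim\sqrt{d\log d}\;\|X\|\,\ev K^{1/2}.
\end{equation}

\section{The One-Particle Operator}\label{oneparticle}

Let $(\pi_1,\pi_2)=-i\hbar\nabla-A$ and $\mathsf a=(\pi_1+i\pi_2)/\sqrt{2\hbar b}$. Then $[\mathsf a,\mathsf a^*]=1$ and $\mathsf n=\mathsf a^*\mathsf a$. We may therefore identify $\mathfrak h$ with $\ell^2(\mathbb N_0)\otimes\mathbb C^d$, with $\mathsf a$ acting on the first factor and $\mathsf n|n\rangle=n|n\rangle$. Let $\mathsf W(\alpha)=\exp(\alpha\mathsf a^*-\bar\alpha\mathsf a)$. Its matrix coefficients are the Fourier--Wigner transforms of the Hermite functions \cite[Chapter 1]{Fol89}:
\begin{equation}\label{laguerre}
\langle j+m|\mathsf W(\alpha)|j\rangle=\sqrt{\frac{j!}{(j+m)!}}\;\alpha^me^{-|\alpha|^2/2}L_j^m(|\alpha|^2),\qquad j,m\geq0,
\end{equation}
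where $L_j^m$ is the associated Laguerre polynomial.

\begin{lemma}\label{factor}
Let $\alpha_k=\sqrt{\pi/d}\,(k_1+ik_2)$. There are unitaries $\tau_k$ on $\mathbb C^d$ such that $u_k=\mathsf W(\alpha_k)\otimes\tau_k$. Moreover, $\tr(\tau_k^*\tau_{k'})=0$ unless $k-k'\in d\mathbb Z^2$. In particular, $t_k=0$ unless $k\in d\mathbb Z^2$.
\end{lemma}
\begin{proof}
We have $[\mathsf a,u_k]=\alpha_ku_k$ and $[\mathsf a^*,u_k]=\bar\alpha_ku_k$, and $\mathsf W(\alpha_k)$ satisfies the same relations. Thus $\mathsf W(\alpha_k)^*u_k$ commutes with $\mathsf a$ and $\mathsf a^*$, so it has the form $1\otimes\tau_k$. Since $u_ku_{k'}=u_{k+k'}$, the Weyl relations show that $\tau_k^*\tau_{k'}$ is a multiple of $\tau_{k'-k}$ and that
\[
\tau_k\tau_{k'}=e^{2\pi i(k_1k_2'-k_2k_1')/d}\,\tau_{k'}\tau_k.
\]
If $k\notin d\mathbb Z^2$, the phase differs from $1$ for some $k'$, and hence $\tr\tau_k=0$. The assertions follow.
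\end{proof}

Let $\Pi_n$ be the projection onto the $n$-th Landau level.

\begin{lemma}\label{density}
For $n\le2\nu$ and all $x$, the kernel of $\Pi_n$ satisfies $\Pi_n(x,x)\lesssim d$.
\end{lemma}
\begin{proof}
The Fourier coefficients of $\Pi_n(x,x)$ are multiples of $\Tr(\Pi_nu_k)=\langle n|\mathsf W(\alpha_k)|n\rangle\tr\tau_k$, so only $k=dl$ with $l\in\mathbb Z^2$ contribute. We bound them by the commutator argument of \cite[Section 4]{Don19}. Since $\alpha^3\mathsf W(\alpha)=[\mathsf a,[\mathsf a,[\mathsf a,\mathsf W(\alpha)]]]$,
\[
|\alpha|^3\,|\langle n|\mathsf W(\alpha)|n\rangle|\le8(n+3)^{3/2}.
\]
As $|\alpha_{dl}|^2=\pi d|l|^2$ and $n\lesssim d$, we get $\Pi_n(x,x)\lesssim d\,(1+\sum_{l\neq0}|l|^{-3})$.
\end{proof}

Let $\mathsf S|n\rangle=|n+1\rangle$ and $\theta_k=\arg\alpha_k$. For $1\le m\le\nu$, define
\[
T_{k,m}=e^{im\theta_k}\,Q(\mathsf S^m\otimes\tau_k)P.
\]
By Lemma \ref{factor},
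\begin{equation}\label{orth}
\Tr(T_{k,m}^*T_{k',m'})=md\,\delta_{kk'}\delta_{mm'}\qquad\text{for }|k-k'|<d.
\end{equation}

\begin{lemma}\label{bessel}
For all $k\in\Zs$ we have $s_k\lesssim d|k|$. For fixed $k\in\Zs$ and $M\geq1$,
\begin{equation}\label{approx}
\limsup_{N\to\infty}\frac1d\Big\|Qu_kP-\sum_{m=1}^MJ_{k,m}T_{k,m}\Big\|_2^2\lesssim\frac{|k|^2}{M}.
\end{equation}
Consequently, $s_k/d\to\bar s_k:=\sum_{m\geq1}mJ_{k,m}^2$.
\end{lemma}
\begin{proof}
If $|k|>d$, then $s_k\le N\lesssim d|k|$. Let $|k|\le d$ and $j<\nu$, and put $p_{nj}=|\langle n|\mathsf W(\alpha_k)|j\rangle|^2$. Then $\sum_np_{nj}=1$ and
\[
\sum_n(n-j)^2p_{nj}=\big\|(\alpha_k\mathsf a^*+\bar\alpha_k\mathsf a+|\alpha_k|^2)|j\rangle\big\|^2=(2j+1)|\alpha_k|^2+|\alpha_k|^4\lesssim|k|^2.
\]
By Chebyshev's inequality,
\[
\frac{s_k}d=\sum_{j<\nu\le n}p_{nj}\lesssim\sum_{j<\nu}\min\Big\{1,\frac{|k|^2}{(\nu-j)^2}\Big\}\lesssim|k|,
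\qquad
\sum_{\substack{j<\nu\le n\\ n-j>M}}p_{nj}\lesssim\sum_{j<\nu}\frac{|k|^2}{\max\{M,\nu-j\}^2}\lesssim\frac{|k|^2}M.
\]
There remain finitely many entries, namely those with $n=j+m$, $m\le M$ and $\nu-m\le j<\nu$. For these, $j|\alpha_k|^2\to|k|^2R^2/4$ by \eqref{limit}. The Mehler--Heine formula \cite[Theorem 8.1.3]{Sze75} states that $j^{-m}L_j^m(x/j)\to x^{-m/2}J_m(2\sqrt x)$ locally uniformly in $x$. So \eqref{laguerre} gives $\langle j+m|\mathsf W(\alpha_k)|j\rangle\to e^{im\theta_k}J_{k,m}$, which proves \eqref{approx}. The limit of $s_k/d$ follows from \eqref{approx} and \eqref{orth} by letting $M\to\infty$.
\end{proof}

\section{Collapsing and Form Estimates}\label{estimates}

\begin{proof}[Proof of Theorem \ref{collapse}]
For $j\geq0$, let $P_j$ and $Q_j$ be the parts of $P$ and $Q$ on which $2^{j-1}\le|\mathsf e|<2^j$. We use the notation $P_{\le j}$, $Q_{<j}$ and so on for their sums. Let $K_j$ be the part of $K$ with $2^{j-1}\le|e_p|<2^j$. Choose the least integer $r$ with $2^r\geq\Lambda^3$, and decompose
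\begin{equation}\label{split}
Pu_kQ=\sum_{j=0}^r\big(P_{\le j}u_kQ_j+P_ju_kQ_{<j}\big)+P_{>r}u_kQ+P_{\le r}u_kQ_{>r}.
\end{equation}

In each of the last two terms, either the hole or the particle has $|\mathsf e|\geq2^r$. By Lemma \ref{fock}(b) and Lemma \ref{bessel}, their contribution to $\sum_{|k|\le\Lambda}\|B_k\psi\|^2$ is at most
\[
C2^{-r}\sum_{0<|k|\le\Lambda}s_k\,\ev K\lesssim d\,\ev K.
\]

For finite-rank projections $P'\le P$ and $Q'\le Q$, write $P'_x=P'(\cdot,x)$ and $Q'_x=Q'(\cdot,x)$. Then
\[
B(P'u_kQ')=\int_{[0,2\pi)^2}e^{ik\cdot x}\,a^*(P'_x)\,a(Q'_x)\,dx.
\]
Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{k\in\mathbb Z^2}\|B(P'u_kQ')\psi\|^2=4\pi^2\int\|a^*(P'_x)a(Q'_x)\psi\|^2dx.
\end{equation}
Take first $P'=P_{\le j}$ and $Q'=Q_j$. By Lemma \ref{density}, $\|a^*(P'_x)\|^2=P'(x,x)\lesssim d\,2^j$. Also
\[
\int\|a(Q'_x)\psi\|^2dx=\ev{\dG(Q_j)}\le2^{1-j}\ev{K_j}.
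\]
Hence \eqref{parseval} is $\lesssim d\,\ev{K_j}$.

Next take $P'=P_j$ and $Q'=Q_{<j}$. We may assume that $P_j\neq0$, so that $Q_{<j}$ involves only levels $n\le2\nu$. The two operators in \eqref{parseval} anticommute. We estimate $\|a(Q'_x)\|^2\lesssim d\,2^j$ and $\int\|a^*(P'_x)\psi\|^2dx\le2^{1-j}\ev{K_j}$, and obtain the same bound.

By the Cauchy--Schwarz inequality in $j$, the sum in \eqref{split} therefore contributes at most
\[
C(r+1)\,d\sum_j\ev{K_j}\lesssim d\,(\log\Lambda)\ev K.\qedhere
\]
\end{proof}

Since $V\in L^2(\mathbb T^2)$, the diamagnetic and Sobolev inequalities show that the interaction is infinitesimally form bounded for each fixed $N$. Thus $H_N$ is defined as a form sum, it has compact resolvent, and its form domain is that of $K$. Put
\[
\mathcal H_N=\frac{H_N-\langle\Phi,H_N\Phi\rangle}{\hbar b},
\]
and let $q_N$ be its quadratic form. Because $N\hbar b=d/2$, the interaction in these units is
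\[
\frac2d\sum_{i<j}V(x_i-x_j)=\frac1d\sum_{k\in\Zs}v_k(\rho_k^*\rho_k-N).
\]
For $2\le\Lambda<d$, we keep only the modes $|k|\le\Lambda$ and define
\begin{equation}\label{qNL}
q_{N,\Lambda}(\psi)=\ev K+\frac1d\sum_{0<|k|\le\Lambda}v_k\big(\|\rho_k\psi\|^2-s_k\|\psi\|^2\big).
\end{equation}

\begin{proposition}\label{remainder}
There is a constant $C$ such that, with $\delta=C\Lambda^{-1/3}$, for all $2\le\Lambda<d$ and $\psi\in\bigwedge^N\mathfrak h$ in the form domain of $K$,
\[
-\delta\,\ev{K+1}\le q_N(\psi)-q_{N,\Lambda}(\psi)\le\delta\,\|(K+1)\psi\|^2.
\]
\end{proposition}
\begin{proof}
Since $\Lambda<d$, terms of size $O(d^{-1/3})\ev{K+1}$ are acceptable.

1. Modes with $|k|>d^6$.

Let $V_>$ be this part of $V$, so that $\|V_>\|_{L^2}\lesssim d^{-6}$. The diamagnetic inequality and the embedding $H^1\subset L^4$ give
\[
|V_>(\cdot-y)|\lesssim d^{-6}(1+\hbar^{-2}h)\lesssim d^{-5}(\mathsf n+\tfrac12)
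\]
as forms, uniformly in $y$. Since $\dG(\mathsf n+\frac12)=K+d\nu^2/2$ and $N\lesssim d^2$,
\[
\frac2d\sum_{i<j}|V_>(x_i-x_j)|\lesssim Nd^{-6}(K+d^3)\lesssim d^{-1}(K+1).
\]
In particular, the expectation of this part in $\Phi$ is $O(d^{-1})$.

2. Rearranging the other modes.

Let $\sum'$ denote the sum over $\Lambda<|k|\le d^6$, and note that $\sum'v_k\lesssim\log d$. By \eqref{rho}, the remaining part of $q_N-q_{N,\Lambda}$ is
\[
\frac1d{\sum}'v_k\big(\|\sigma_k\psi\|^2-s_k\|\psi\|^2+2\operatorname{Re}\bar t_k\ev{\sigma_k}\big).
\]
We complete a square, in the manner of \cite{CHN24}. Expand $\sigma_k=(B_k+D_k)+B_{-k}^*$ and use
\begin{align*}
\|B_{-k}^*\psi\|^2&=\|B_{-k}\psi\|^2+s_k\|\psi\|^2+O(\ev\cN),\\
\langle B_{-k}^*\psi,D_k\psi\rangle&=\langle D_{-k}\psi,B_{-k}\psi\rangle+\ev{[B_{-k},D_k]}.
\end{align*}
The first identity comes from Lemma \ref{fock}(a) and (c). Since $v_k=v_{-k}$, we may replace $-k$ by $k$ in the first term of each right side. This yields
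\begin{multline}\label{square}
{\sum}'v_k\big(\|\sigma_k\psi\|^2-s_k\|\psi\|^2\big)={\sum}'v_k\Big(\|(2B_k+D_k)\psi\|^2-2\|B_k\psi\|^2\\
+2\operatorname{Re}\langle B_{-k}^*\psi,B_k\psi\rangle+2\operatorname{Re}\ev{[B_{-k},D_k]}+O(\ev\cN)\Big).
\end{multline}

3. The pair terms.

Let $\lambda\in\{\Lambda,2\Lambda,4\Lambda,\dots\}$. Theorem \ref{collapse}, Lemma \ref{fock}(d) and Lemma \ref{bessel} give
\[
\sum_{\lambda<|k|\le2\lambda}\|B_k\psi\|^2\lesssim d(\log\lambda)\ev K,\qquad
\sum_{\lambda<|k|\le2\lambda}\|B_{-k}^*\psi\|^2\lesssim d\lambda^3\ev{K+1}.
\]
On this shell $v_k\lesssim\lambda^{-2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{pair}
\frac1d{\sum}'v_k\big(\|B_k\psi\|^2+\|B_{-k}^*\psi\|\|B_k\psi\|\big)\lesssim\sum_\lambda\Big(\frac{\log\lambda}{\lambda}\Big)^{1/2}\ev{K+1}\lesssim\Lambda^{-1/3}\ev{K+1}.
\end{equation}

4. The commutators and the terms with $t_k$.

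By Lemma \ref{fock}(c), $[B_{-k},D_k]=B(Y)$ with $\|Y\|\le2$. So \eqref{crude} and Lemma \ref{fock}(a) give
\[
|\ev{[B_{-k},D_k]}|+|\ev{\sigma_k}|+\ev\cN\lesssim\sqrt{d\log d}\;\ev{K+1}.
\]
By Lemma \ref{factor} and the bound $|t_k|\le N$,
\[
{\sum}'v_k|t_k|\lesssim N\sum_{0<|l|\le d^5}|dl|^{-2}\lesssim\log d.
\]
The last two terms of \eqref{square} and the terms with $t_k$ therefore contribute $O(d^{-1/2}\log^{3/2}d)\ev{K+1}$ to $q_N-q_{N,\Lambda}$.

5. The square.

The first term in \eqref{square} is nonnegative, which completes the proof of the lower bound. For the upper bound, use
\[
\|(2B_k+D_k)\psi\|^2\le8\|B_k\psi\|^2+2\|\cN\psi\|^2,
\]
together with \eqref{pair} and $d^{-1}\sum'v_k\lesssim d^{-1}\log d$.
\end{proof}

Fix $\Lambda$ so that $\delta\le\frac12$. Dropping the positive terms $\|\rho_k\psi\|^2$ in \eqref{qNL} and using $s_k\lesssim d|k|$, we find a constant $C_0$ such that, for large $N$,
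\begin{equation}\label{coercive}
\mathcal H_N+C_0\geq\tfrac12(K+1).
\end{equation}

\section{The Spectrum of the System}\label{spectrum}

The number of states below a fixed rescaled energy diverges with $N$, so the usual compactness arguments are not available. We work instead in an ultraproduct; Section \ref{ultra} recalls the facts that we need. Fix a free ultrafilter $\cU$ on the sequence of values of $N$. Let $\mathfrak H_\infty$ be the ultraproduct of the spaces $\bigwedge^N\mathfrak h$, and write $[\psi_N]$ for the class of a bounded sequence.

For an integer $j\geq0$, let $\cG_j\subset\mathfrak H_\infty$ be the ultraproduct of the spaces $\ker(K-j)$. These subspaces are mutually orthogonal, and $\cG_0=\mathbb C[\Phi]$. Let $\cG_{\rm fin}$ be their algebraic sum, let $\cG$ be its closure, and let $\Pi_\cG$ be the projection onto $\cG$. Let $K_\infty$ be the self-adjoint operator on $\cG$ that equals $j$ on $\cG_j$. We always represent a vector of $\cG_{\rm fin}$ by a sequence in the ranges of $\one(K\le M)$, for some fixed $M$.

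Suppose that $\langle\psi_N,(K+1)\psi_N\rangle$ is bounded. Then $\|\one(K>M)\psi_N\|^2=O(1/M)$ uniformly in $N$. Hence $\psi=[\psi_N]$ belongs to $\cG$, and
\begin{equation}\label{fatouK}
\ev{K_\infty}\le\lim_\cU\langle\psi_N,K\psi_N\rangle.
\end{equation}

\subsection{The collective modes}

Following the bosonization scheme of Tomonaga \cite{Tom50} and its Landau level version \cite{WCC97}, set
\[
c_{k,m}^{(N)}=(md)^{-1/2}B(T_{k,m}^*).
\]
This operator lowers $K$ by $m$, and its adjoint raises $K$ by $m$. By Lemma \ref{fock}(b), (d) and \eqref{orth}, both are bounded on $\ker(K-j)$ uniformly in $N$. They therefore induce operators $c_{k,m}$ and $c_{k,m}^*$ on $\cG_{\rm fin}$, which are bounded on each $\cG_j$. By Lemma \ref{fock}(a), (c) and \eqref{orth}, for fixed indices and large $N$,
\[
[c^{(N)}_{k,m},c^{(N)}_{k',m'}]=0,\qquad
\big\|\big([c^{(N)}_{k,m},(c^{(N)}_{k',m'})^*]-\delta_{kk'}\delta_{mm'}\big)\psi\big\|\le d^{-1}\|\cN\psi\|.
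\]
So the canonical commutation relations hold exactly on $\cG_{\rm fin}$.

Let $\mathcal D_j\subset\cG_j$ be the subspace annihilated by every $c_{k,m}$. Put $\mathcal D=\bigoplus_j\mathcal D_j$, and let $K_{\mathcal D}$ equal $j$ on $\mathcal D_j$. Note that $\mathcal D_0=\cG_0$ is one-dimensional.

\begin{lemma}\label{tensor}
There is a unitary identification $\cG=\mathcal F\otimes\mathcal D$ under which the $c_{k,m}$ are the annihilation operators of $\mathcal F$, and
\[
K_\infty=\mathbb K\otimes1+1\otimes K_{\mathcal D},\qquad \mathbb K=\sum_{k,m}m\,c_{k,m}^*c_{k,m}.
\]
\end{lemma}
\begin{proof}
Let $\Omega$ be the vacuum of $\mathcal F$. For $\chi\in\mathcal D_j$, send $c_{k_1,m_1}^*\cdots c_{k_n,m_n}^*\Omega\otimes\chi$ to $c_{k_1,m_1}^*\cdots c_{k_n,m_n}^*\chi$. By the commutation relations this extends to an isometry, and it respects the gradings.

We show by induction on $j$ that its range contains $\cG_j$. The range contains $\mathcal D_j$. By the inductive hypothesis, it also contains every $c_{k,m}^*\cG_{j-m}$. A vector of $\cG_j$ that is orthogonal to all the latter spaces is annihilated by every $c_{k,m}$, so it lies in $\mathcal D_j$.
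\end{proof}

Define the limiting density fields by
\begin{equation}\label{phi}
\phi_k=\beta_k^*+\beta_{-k},\qquad \beta_k=\sum_{m\geq1}\sqrt m\,J_{k,m}\,c_{k,m}.
\end{equation}
They are bounded relative to $(K_\infty+1)^{1/2}$, and $\phi_k^*=\phi_{-k}$ on the form domain of $K_\infty$.

\begin{lemma}\label{field}
Let $k\in\Zs$.
\begin{enumerate}
\item[(a)] If $\chi=[\chi_N]\in\cG_{\rm fin}$, then $[d^{-1/2}\rho_k\chi_N]=\phi_k\chi$.
\item[(b)] If $\langle\psi_N,(K+1)\psi_N\rangle$ is bounded and $\psi=[\psi_N]$, then
\[
\lim_\cU d^{-1}\|\rho_k\psi_N\|^2\geq\|\phi_k\psi\|^2.
\]
If equality holds, then $[d^{-1/2}\rho_k\psi_N]=\phi_k\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $N$ we have $t_k=0$. Also $d^{-1/2}D_k\chi_N\to0$ by Lemma \ref{fock}(a). Recall that $B_{-k}^*=\dG(Qu_kP)$. By \eqref{approx} and Lemma \ref{fock}(b), (d),
\[
\Big\|[d^{-1/2}B_{-k}^*\chi_N]-\sum_{m\le M}\sqrt m\,J_{k,m}c_{k,m}^*\chi\Big\|\lesssim|k|M^{-1/2}\,\|(K_\infty+1)^{1/2}\chi\|.
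\]
Letting $M\to\infty$ gives $[d^{-1/2}B_{-k}^*\chi_N]=\beta_k^*\chi$. In the same way, $[d^{-1/2}B_k\chi_N]=\beta_{-k}\chi$. This proves (a).

In (b) we may assume that the limit is finite, so that $\xi=[d^{-1/2}\rho_k\psi_N]$ is defined. For $\chi\in\cG_{\rm fin}$, part (a) gives
\[
\langle\chi,\xi\rangle=\lim_\cU\langle d^{-1/2}\rho_{-k}\chi_N,\psi_N\rangle=\langle\phi_{-k}\chi,\psi\rangle=\langle\chi,\phi_k\psi\rangle.
\]
Hence $\Pi_\cG\xi=\phi_k\psi$, and both assertions follow.
\end{proof}

\subsection{Convergence of the resolvent}

On the form domain of $K_\infty$, let
\[
q_\Lambda(\psi)=\ev{K_\infty}+\sum_{0<|k|\le\Lambda}v_k\big(\|\phi_k\psi\|^2-\bar s_k\|\psi\|^2\big).
\]
By Lemma \ref{tensor} and Lemma \ref{quadratic} of the appendix, $q_\Lambda$ converges as $\Lambda\to\infty$ to the form $q$ of the operator
\[
\mathbb B_\infty=\mathbb B\otimes1+1\otimes K_{\mathcal D}.
\]
Here $\mathbb B$ is the quadratic Hamiltonian on $\mathcal F$ defined in that lemma. After enlarging $C_0$, the form $q+C_0$ is comparable to the form of $K_\infty+1$. In particular, $\cG_{\rm fin}$ is a form core.

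\begin{lemma}\label{gamma}
\begin{enumerate}
\item[(a)] If $\chi=[\chi_N]\in\cG_{\rm fin}$, then $\lim_\cU q_N(\chi_N)=q(\chi)$.
\item[(b)] If $\langle\psi_N,(K+1)\psi_N\rangle$ is bounded and $\psi=[\psi_N]$, then $\lim_\cU q_N(\psi_N)\geq q(\psi)$. If equality holds, then $[d^{-1/2}\rho_k\psi_N]=\phi_k\psi$ for every $k$ with $v_k>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{bessel} and Lemma \ref{field}(a), $\lim_\cU q_{N,\Lambda}(\chi_N)=q_\Lambda(\chi)$. Part (a) follows from Proposition \ref{remainder} by letting $\Lambda\to\infty$.

For (b), let $\Delta_k=\lim_\cU d^{-1}\|\rho_k\psi_N\|^2-\|\phi_k\psi\|^2$. This is nonnegative by Lemma \ref{field}(b). By \eqref{fatouK} and the lower bound in Proposition \ref{remainder},
\[
\lim_\cU q_N(\psi_N)\geq q_\Lambda(\psi)+\sum_{0<|k|\le\Lambda,\ v_k>0}v_k\Delta_k-O(\Lambda^{-1/3}).
\]
Let $\Lambda\to\infty$ to obtain the inequality. In the case of equality, $\Delta_k=0$ whenever $v_k>0$, and Lemma \ref{field}(b) applies.
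\end{proof}

\begin{proposition}\label{resolvent}
For every continuous $f$ vanishing at infinity and every $\xi=[\xi_N]\in\mathfrak H_\infty$,
\[
[f(\mathcal H_N)\xi_N]=f(\mathbb B_\infty)\Pi_\cG\xi.
\]
\end{proposition}
\begin{proof}
We use the variational characterization of the resolvent, as in Mosco convergence of forms. The vector $\psi_N=(\mathcal H_N+C_0)^{-1}\xi_N$ minimizes
\[
F_N(\varphi)=q_N(\varphi)+C_0\|\varphi\|^2-2\operatorname{Re}\langle\xi_N,\varphi\rangle.
\]
By \eqref{coercive}, $\langle\psi_N,(K+1)\psi_N\rangle$ is bounded. Put $\psi=[\psi_N]$, and define $F$ on the form domain of $K_\infty$ in the same way from $q$ and $\xi$. For every $\chi\in\cG_{\rm fin}$, Lemma \ref{gamma} gives
\[
F(\psi)\le\lim_\cU F_N(\psi_N)\le\lim_\cU F_N(\chi_N)=F(\chi).
\]
Since $\cG_{\rm fin}$ is a form core, $\psi$ minimizes $F$. That is, $\psi=(\mathbb B_\infty+C_0)^{-1}\Pi_\cG\xi$.

All the resolvents have spectrum in $[0,2]$. The general case follows by approximating $f$ uniformly by polynomials in $(\,\cdot+C_0)^{-1}$ without constant term.
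\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma=E_c+\sigma(\mathbb H)$, and let $I$ be a compact interval with endpoints outside $\Sigma$. By Lemma \ref{quadratic}, $\sigma(\mathbb B)=\Sigma$. By Remark \ref{ess}, $\Sigma+j\subset\Sigma$ for all integers $j\geq1$, and so $\sigma(\mathbb B_\infty)=\Sigma$. We claim that
\begin{equation}\label{dark}
\mathbf n(\mathbb B_\infty,I)=\mathbf n(\mathbb H+E_c,I).
\end{equation}
If $I$ meets $\Sigma+j$ for some $j\geq1$, then the interior of $I$ meets the essential spectrum of $\mathbb H+E_c$, and both sides are infinite. Otherwise only $\mathcal F\otimes\mathcal D_0$ contributes to the left side, and \eqref{dark} follows from Lemma \ref{quadratic}(b).

Choose an open neighborhood $O$ of the endpoints of $I$ whose closure is compact and disjoint from $\Sigma$. Apply Proposition \ref{resolvent} to a continuous compactly supported function $g$ that equals $1$ on $O$ and $0$ on $\Sigma$. This gives $\lim_\cU\|g(\mathcal H_N)\|=0$. Hence $\mathcal H_N$ has no spectrum in $O$ for $\cU$-almost all $N$.

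Now apply Proposition \ref{resolvent} to a continuous function that equals $\one_I$ outside $O$. It shows that the ultraproduct of the projections $\one_I(\mathcal H_N)$ is $\one_I(\mathbb B_\infty)\Pi_\cG$. Taking ranks and using \eqref{dark}, we get
\begin{equation}\label{unshifted}
\lim_\cU\mathbf n(\mathcal H_N,I)=\mathbf n(\mathbb H+E_c,I).
\end{equation}
The right side does not depend on $\cU$, so \eqref{unshifted} holds as an ordinary limit.

The bottom of the spectrum of $\mathbb H$ is the simple eigenvalue $0$, and the rest lies in $[1,\infty)$. By \eqref{coercive} and \eqref{unshifted}, the lowest eigenvalue of $\mathcal H_N$ is simple for large $N$ and converges to $E_c$. Finally, \eqref{unshifted} is unchanged under small displacements of the endpoints of $I$, so it implies \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We have $q_N(\Psi_N)\to E_c$, so $\langle\Psi_N,K\Psi_N\rangle$ is bounded by \eqref{coercive}. Let $\Psi=[\Psi_N]\in\cG$, a unit vector. Lemma \ref{gamma}(b) gives $q(\Psi)\le E_c$. Therefore $q(\Psi)=E_c$, and $\Psi$ is the ground state of $\mathbb B$, viewed in $\mathcal F\otimes\mathcal D_0$. By the case of equality in Lemma \ref{gamma}(b),
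\[
[d^{-1/2}\rho_k\Psi_N]=\phi_k\Psi.
\]
For $f$ vanishing at infinity, Proposition \ref{resolvent} and Lemma \ref{quadratic}(c) now give the stated limit along $\cU$. The total masses of the spectral measures also converge, so the limit extends to bounded continuous $f$. It does not depend on $\cU$, and is therefore an ordinary limit.
\end{proof}

\section{Conclusion}\label{conclusion}

We have shown that the RPA gives the whole low-lying spectrum of \eqref{HN} on the scale $\hbar b$, for all potentials satisfying \eqref{potential}. Several related problems are not settled here.

The potential $1/|x|$, for which $v_k\sim|k|^{-1}$, is not covered. For it the sum $E_c$ diverges, and the Fermi sea has to be dressed before the excitations can be described. We expect \eqref{count} to remain true.

Our torus has a fixed size, comparable to the cyclotron radius, and we make no claim about the thermodynamic limit. The argument also gives no rate of convergence. In particular, it does not resolve the clusters of eigenvalues near the essential spectrum of $\mathbb H$. That finer structure should be governed by the screened interaction of Aleiner and Glazman \cite{AG95}, as should the spectrum at non-integer filling.

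\section{Appendix}

\subsection{Ultraproducts}\label{ultra}

See \cite{Hei80} for background. The ultraproduct of Hilbert spaces $\mathfrak H_N$ is the space of bounded sequences, modulo those with $\lim_\cU\|\psi_N\|=0$. It is a Hilbert space with inner product $\lim_\cU\langle\varphi_N,\psi_N\rangle$. A sequence needs to be defined and bounded only on a set belonging to $\cU$.

A bounded sequence of operators $T_N$ acts by $[\psi_N]\mapsto[T_N\psi_N]$. The resulting operator has norm $\lim_\cU\|T_N\|$, and the construction respects sums, products and adjoints. If the $T_N$ are orthogonal projections, their ultraproduct is an orthogonal projection of rank $\lim_\cU\operatorname{rank}T_N$, where all infinite ranks are denoted by $\infty$. Finally, a sequence in $[-\infty,\infty]$ converges if its limit along every free ultrafilter is the same.

\subsection{The quadratic Hamiltonian}

In this subsection $\mathbb K$, $\beta_k$ and $\phi_k$ act on $\mathcal F$.

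\begin{lemma}\label{quadratic}
\begin{enumerate}
\item[(a)] The series
\[
\mathfrak b(\psi)=\ev{\mathbb K}+\sum_{k\in\Zs}v_k\big(\|\phi_k\psi\|^2-\bar s_k\|\psi\|^2\big)
\]
converges on the form domain of $\mathbb K$, and its tail $|k|>\Lambda$ is $O(\Lambda^{-1/2})\ev{\mathbb K+1}$. For large $C$, the form $\mathfrak b+C$ is comparable to that of $\mathbb K+1$. Hence $\mathfrak b$ defines a self-adjoint operator $\mathbb B$.
\item[(b)] The operators $\mathbb B-E_c$ and $\mathbb H$ have the same spectrum. For compact intervals $I$ with endpoints outside it, $\mathbf n(\mathbb B-E_c,I)=\mathbf n(\mathbb H,I)$.
\item[(c)] Let $\Psi$ be the normalized ground state of $\mathbb B$. If $v_k>0$ and $f$ is bounded and continuous, then
\[
\langle\phi_k\Psi,f(\mathbb B-E_c)\phi_k\Psi\rangle=\sum_{\omega>0:\ \varepsilon_k(\omega)=0}\frac{f(\omega)}{2v_k\varepsilon_k'(\omega)}.
\]
\end{enumerate}
\end{lemma}
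\begin{proof}
(a) By the Cauchy--Schwarz inequality, $\|\beta_k\psi\|^2\le\sum_mm\|c_{k,m}\psi\|^2$, and so $\sum_k\|\beta_k\psi\|^2\le\ev{\mathbb K}$. Moreover, $\|\beta_k^*\psi\|^2=\|\beta_k\psi\|^2+\bar s_k\|\psi\|^2$ and $\bar s_k\lesssim|k|$. Thus
\[
\|\phi_k\psi\|^2-\bar s_k\|\psi\|^2=\|\beta_k\psi\|^2+\|\beta_{-k}\psi\|^2+2\operatorname{Re}\langle\beta_k^*\psi,\beta_{-k}\psi\rangle.
\]
The tail bound follows from the Cauchy--Schwarz inequality and $\sum_{|k|>\Lambda}|k|v_k^2\lesssim\Lambda^{-1}$. Fix $\Lambda$ large. Each of the finitely many remaining terms lies between $-C\|\psi\|^2$ and $C\ev{\mathbb K+1}$, which gives the comparison.

(b) Replace $J_{k,m}$ by $0$ whenever $|k|>n$ or $m>n$, and mark the resulting objects by a superscript $(n)$. The bounds in (a) are uniform in $n$, and they show that $\mathfrak b^{(n)}-\mathfrak b=o(1)\ev{\mathbb K+1}$. Hence $\mathbb B^{(n)}\to\mathbb B$ in the norm resolvent sense. Similarly, $\mathsf A_k^{(n)}-\mathsf A_k$ is $o(1)$ as a form relative to $\mathsf m^2$, uniformly in $k$. By the min-max principle, $\sup_{k,m}|\omega^{(n)}_{k,m}/\omega_{k,m}-1|\to0$, so $\mathbb H^{(n)}\to\mathbb H$ in the norm resolvent sense.

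Only finitely many modes are coupled in $\mathbb B^{(n)}$, so it can be diagonalized directly. For each pair $\{k,-k\}$, introduce the independent modes
\[
c_m^+=\frac{c_{k,m}+c_{-k,m}}{\sqrt2},\qquad c_m^-=\frac{c_{k,m}-c_{-k,m}}{i\sqrt2}.
\]
Let $x_m^\pm=(c_m^\pm+(c_m^\pm)^*)/\sqrt{2m}$, with conjugate momenta $p_m^\pm$. Then
\[
\phi_k^{(n)}=w_k^{(n)}\cdot x^+-i\,w_k^{(n)}\cdot x^-.
\]
The modes $\pm k$ with $m\le n$ therefore contribute two copies of
\[
\frac12\big(|p|^2+x\cdot\mathsf A_k^{(n)}x\big)-\frac12\sum_{m\le n}m-v_k\bar s_k^{(n)},
\]
where $\mathsf A_k^{(n)}$ is restricted to $m\le n$. It follows that $\mathbb B^{(n)}$ is unitarily equivalent to $\mathbb H^{(n)}+E^{(n)}$, with
\[
E^{(n)}=\sum_{k\in\Zs}\Big(\frac12\sum_m(\omega^{(n)}_{k,m}-m)-v_k\bar s_k^{(n)}\Big).
\]
The rank-one determinant formula gives $\varepsilon_k^{(n)}(it)=\prod_m\big((\omega^{(n)}_{k,m})^2+t^2\big)/(m^2+t^2)$. Also
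\[
\int_0^\infty\log\frac{\omega^2+t^2}{m^2+t^2}\,dt=\pi(\omega-m),\qquad
\frac1{2\pi}\int_0^\infty\big(\varepsilon_k^{(n)}(it)-1\big)\,dt=v_k\bar s_k^{(n)}.
\]
So $E^{(n)}$ is given by \eqref{dielectric} with $\varepsilon_k^{(n)}$ in place of $\varepsilon_k$. By \eqref{basic} and dominated convergence, $E^{(n)}\to E_c$. Part (b) now follows from the two norm resolvent limits.

(c) In normal coordinates, $\phi_k^{(n)}\Psi^{(n)}$ is a superposition of states with one quantum. A normalized eigenvector $y$ of $\mathsf A_k^{(n)}$ with eigenvalue $\omega^2$ contributes the weight $|\langle w_k^{(n)},y\rangle|^2/\omega$ at the energy $\omega$. The ground state of $\mathbb B$ is simple and isolated, so with suitable phases $\Psi^{(n)}\to\Psi$ in form norm. Hence $\phi_k^{(n)}\Psi^{(n)}\to\phi_k\Psi$. Passing to the limit,
\[
\langle\phi_k\Psi,f(\mathbb B-E_c)\phi_k\Psi\rangle=\big\langle w_k,\mathsf A_k^{-1/2}f(\mathsf A_k^{1/2})w_k\big\rangle.
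\]
The resolvent formula for a rank-one perturbation reads
\[
\langle w_k,(\mathsf A_k-\omega^2)^{-1}w_k\rangle=\frac1{4v_k}\Big(1-\frac1{\varepsilon_k(\omega)}\Big).
\]
Thus the spectral measure of $w_k$ is carried by the squares of the zeros of $\varepsilon_k$. At a zero $\omega>0$ its mass is $\omega/(2v_k\varepsilon_k'(\omega))$, which proves (c).
\end{proof}

\end{document}
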